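\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\C{\mathbf C}
\def\R{\mathbf R}
\def\F{\mathbf F}
\def\T{\mathbf T}
\def\O{\mathcal O}
\def\cU{\mathcal U}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\gp{\mathfrak p}
\def\gq{\mathfrak q}
\def\gr{\mathfrak r}
\def\gs{\mathfrak s}
\def\gf{\mathfrak f}
\def\Fh{\widehat F^\times}
\def\Kh{\widehat K^\times}
\def\antiK{K^{\rm anti}}
\def\mat#1#2#3#4{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Fr{Fr}
\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\nrd{nrd}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Nm{N}

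\title{Anticyclotomic $\mu$-invariants of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Iwasawa $\mu$-invariant of the anticyclotomic
$\Z_p^d$-extension of a CM field of degree $2d$ is zero, for every CM field
and every prime $p$. It follows that every abelian extension of a CM field has
$\mu=0$ for a dense open set of its $\Z_p$-extensions. In place of elliptic
units, we use the Kummer classes of CM points in a noncongruence cover of a
Shimura curve.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $K$ be a CM field, let $F$ be its maximal real subfield, of degree $d$,
and let $p$ be a prime. A $\Z_p$-extension of $K$ is {\it anticyclotomic\/} if
it is Galois over $F$ and complex conjugation acts on $\Z_p$ by inversion. The
compositum $\antiK$ of all such extensions has group $\Z_p^d$. For $d=1$ and
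$p=3$ ramified in $K$, this is the tower whose layers were computed by
Br\"oker, Hubbard and Washington \cite{BHW}. For a nonempty set $\Sigma$ of
primes of $F$ above $p$, we let $K_\Sigma\subseteq\antiK$ be the compositum of
the anticyclotomic $\Z_p$-extensions that are unramified outside $\Sigma$. Its
Galois group over $K$ has $\Z_p$-rank $\sum_{\gq\in\Sigma}[F_\gq:\Q_p]$.

This article concerns the growth of class numbers in these towers. For a
$\Z_p^\delta$-extension $L_\infty$ of a number field $L$, let $X(L_\infty)$ be
the Galois group of the maximal unramified abelian pro-$p$ extension of
$L_\infty$. The invariant $\mu=\mu(L_\infty/L)$, also written $m_0$, is the
exponent of $p$ in the characteristic power series of $X(L_\infty)$. By
\cite{CM}, the exponent of $p$ in the class number of the $n$-th layer is
$$
\mu\, p^{\delta n}+O(np^{(\delta-1)n}).
$$
Our main result is an analogue of the Ferrero--Washington theorem in which the
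base field $\Q$ is replaced by an arbitrary CM field.

\begin{theorem}\label{main}
For every CM field $K$ and every prime $p$, we have $\mu(\antiK/K)=0$.

More generally, assume that the primes of $F$ above $p$ that are not in
$\Sigma$ split in $K$. Let $L/K$ be a finite abelian extension, and assume
that every prime $w\nmid p$ of $K$ whose ramification index in $L$ is
divisible by $p$ is split over $F$. Then $\mu(LK_\Sigma/L)=0$, and the weak
Leopoldt conjecture holds for $LK_\Sigma/L$.
\end{theorem}

The condition on $L/K$ cannot be dropped, see Example \ref{iwasawaex}. It
disappears once we also allow the cyclotomic direction.

\begin{theorem}\label{generic}
Let $L$ be a finite abelian extension of a CM field, let $p$ be a prime, and
let $\widetilde L$ be the compositum of all $\Z_p$-extensions of $L$. Then
$\mu(\widetilde L/L)=0$. Furthermore, there is a dense open subset of the
space of continuous surjections $\Gal(\widetilde L/L)\to\Z_p$ whose members
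all define $\Z_p$-extensions of $L$ with $\mu=0$.
\end{theorem}

Greenberg's generalized conjecture \cite{Gr} predicts that the characteristic
power series of $X(\widetilde L)$ is a unit. Theorem \ref{generic} shows that
it is prime to $p$. We do not prove that the cyclotomic $\Z_p$-extension
belongs to the open set, and we obtain no information on $\lambda$-invariants.

Earlier vanishing theorems include those of Ferrero and Washington \cite{FW}
for cyclotomic towers of abelian number fields, and of Gillard \cite{Gi} and
Schneps \cite{Sc} for the tower ramified at one split prime of an imaginary
quadratic field. When all primes above $p$ split in $K/F$, one can approach
anticyclotomic towers by combining Hida's theorem \cite{Hi3} on Katz $p$-adic
$L$-functions with a main conjecture \cite{Ru,Hi2}. For $d>1$ this needs
hypotheses on the character that exclude the case $L=K$. The papers
\cite{Fu,Ya} treat many $\Z_p$-extensions of quadratic and quartic CM fields,
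assuming that the cyclotomic invariants are small. Towers with $\mu>0$ are
constructed in \cite{Iw} and studied in \cite{HW}. A proof of the cyclotomic
conjecture for CM fields is claimed in the preprint \cite{Mi}; as far as we
know it has not been confirmed, and we make no use of it.

For $d>1$, no analogue of the elliptic units is known. Our starting point is
the observation, found in the work of Gross \cite{Gro}, that for $d=1$ elliptic
units describe the fibres over CM points in an Eisenstein cover of a modular
curve. Such covers also exist for Shimura curves. We obtain one in Sections
\ref{eis} and \ref{covers} from a congruence in the style of Ribet and Wiles
\cite{Wi2}. In Section \ref{classes} we form its Kummer classes at CM points,
following the construction of Howard \cite{Ho} and Fouquet \cite{Fo}. Sections
\ref{super} and \ref{nonvan} show that these classes are nonzero. The idea of
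combining Ihara's work \cite{Ih} with equidistribution for this purpose is due
to Cornut \cite{Co} and Vatsal \cite{Va1}. The congruence subgroup theorem
needed in our setting is due to Prasad and Rapinchuk \cite{PR}. We conclude in
Section \ref{koly} with Kolyvagin's method \cite{Ko,Ne2}.

\section{Class groups and Galois cohomology}\label{cohom}

Throughout the paper, $\Sigma$ satisfies the assumption of Theorem \ref{main},
and $\F$ is a finite field of characteristic $p$ that we enlarge when needed.
We write $G_E$ for the absolute Galois group of a field $E$ and fix a complex
conjugation $c\in G_F$. The $p$-adic cyclotomic character is $\varepsilon$, and
$\omega$ is its reduction. A hat denotes finite ad\`eles, and $K_v=K\otimes F_v$
for a prime $v$ of $F$. We identify Galois characters with id\`ele class
characters, letting a uniformizer $\varpi_v$ correspond to the arithmetic
Frobenius.

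The group $\Gamma=\Gal(K_\Sigma/K)$ is the quotient of
$$
\Kh\big/K^\times\Fh\prod_{v\notin\Sigma}O_{K,v}^\times
$$
by its finite torsion subgroup. We put $\Omega=\F[[\Gamma]]$, an integral
domain, and let $\kappa\colon G_K\to\Gamma\subset\Omega^\times$ be the natural
map. A character $\eta\colon G_K\to\F^\times$ gives two Galois modules that are
free of rank one over $\Omega$,
$$
A_\eta=\Omega(\eta\kappa)\quad\textrm{and}\quad
A_\eta^*=\Hom_\Omega(A_\eta,\Omega)(1)=\Omega(\omega\eta^{-1}\kappa^{-1}).
$$
The words ``torsion'' and ``rank'' for their cohomology refer to $\Omega$. In
this section we deduce our main results from the following theorem, whose proof
occupies the rest of the paper.

\begin{theorem}\label{htwo}
Let $\theta\colon G_K\to\F^\times$ be a character. Let $S$ be the set of primes
of $F$ that divide $p$ or lie below a prime at which $\theta$ ramifies, and let
$G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified
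outside $S$. Then $H^2(G_{K,S},A_\theta)$ is torsion.
\end{theorem}

We freely use local duality, Poitou--Tate duality and the Euler characteristic
formulas with coefficients in $\Omega$, see \cite[Ch.~4--5]{Ne1}. Since $K$ is
totally imaginary, $p=2$ is no exception.

\begin{lemma}\label{local}
Let $w$ be a prime of $K$ above $v$.
\begin{enumerate}
\item[(a)] If $v\mid p$ or if $v$ splits in $K$, then $\kappa(G_{K_w})\ne1$.
\item[(b)] Suppose that $\kappa(G_{K_w})\neq1$, or that $w\nmid p$ and $\eta$
ramifies at $w$. Then $H^2(K_w,A_\eta)$ is torsion. If $w\nmid p$, then so is
$H^1(K_w,A_\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in\Sigma$, the inertia group has infinite image because
$O_K^\times/O_F^\times$ is finite. Let $v\notin\Sigma$ be split, and suppose
that a positive power of a uniformizer at $w$ lies in
$K^\times\Fh\prod_{u\notin\Sigma}O_{K,u}^\times$. Looking at a prime of $\Sigma$
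shows that the factor from $K^\times$ lies in $F$. The valuations at $w$ and
$\overline w$ then agree, which is absurd. This proves (a). In (b), neither
$A_\eta$ nor $A_\eta^*$ has nonzero invariants under $G_{K_w}$. Now apply local
duality and the Euler characteristic formula.
\end{proof}

Fix $i\in\{0,1\}$. Let $L$ be a totally imaginary number field, $T$ a finite set
of primes containing those above $p$, and
$\gamma\colon G_L\to\Gamma'\cong\Z_p^\delta$ a continuous homomorphism. We put
$$
H(L,T,\gamma)=H^2\bigl(G_{L,T},\F[[\Gamma']](\gamma\omega^i)\bigr).
$$
This is a finitely generated $\F[[\Gamma']]$-module, and we call $(L,T,\gamma)$
{\it good\/} if it is torsion.

\begin{lemma}\label{formal} The following hold.
\begin{enumerate}
\item[(a)] For $\beta\colon\Gamma'\to\Gamma''$ we have
$H(L,T,\beta\gamma)=H(L,T,\gamma)\otimes_{\F[[\Gamma']]}\F[[\Gamma'']]$. If
$(L,T,\beta\gamma)$ is good, then so is $(L,T,\gamma)$.
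\item[(b)] Adding to $T$ a prime $w$ with $\gamma(G_{L_w})\ne1$ does not change
whether the triple is good.
\item[(c)] If $(L,T,\gamma)$ is good and $L'/L$ is a finite Galois
$p$-extension unramified outside $T$, then $(L',T,\gamma)$ is good.
\item[(d)] Let $i=1$. If $(L,T,\gamma)$ is good, $\gamma$ is surjective, and
$\gamma(G_{L_w})\ne1$ for all $w\in T$, then the extension $L_\infty/L$ defined
by $\gamma$ has $\mu=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The formula in (a) holds since $G_{L,T}$ has $p$-cohomological dimension at most
2. A finitely generated module that is not torsion has nonzero fibre at every
prime ideal, which gives the rest of (a). In (b), the local terms in the
localization sequence are the invariants and coinvariants of Frobenius on
$\F[[\Gamma']](\gamma\omega^{i-1})$, and these are torsion. Part (c) follows
from Shapiro's lemma, as $\F[\Gal(L'/L)]$ is an iterated extension of trivial
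modules.

For (d), let $X_T$ be the quotient of $X(L_\infty)$ by the decomposition groups
above $T$. Kummer theory embeds $X_T/pX_T$ in $H(L,T,\gamma)$. The
decomposition groups above $w\in T$ generate a quotient of
$\Z_p[[\Gamma'/\gamma(G_{L_w})]]$. Hence $X(L_\infty)/pX(L_\infty)$ is torsion
over $\F_p[[\Gamma']]$, and this means that $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{generic}]
Let $L/K$ be abelian, let $L_0$ be the fixed field of the $p$-part of
$\Gal(L/K)$, and let $T_0$ be the set of primes above $p$. Let $\alpha$ run over
the $\F$-valued characters of $\Gal(L_0/K)$, and let $j_\alpha$ be the inclusion
of the open subscheme of $\operatorname{Spec}O_K[1/p]$ where $\alpha$ is
unramified. The direct image of the constant sheaf $\F$ on
$\operatorname{Spec}O_{L_0}[1/p]$ is $\bigoplus j_{\alpha*}\alpha$. We have
$j_{\alpha*}\alpha=Rj_{\alpha*}\alpha$, because an inertia group away from $p$
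has no cohomology in a nontrivial character with values in $\F^\times$.
Theorem \ref{htwo} for the characters $\alpha\omega^i$, together with the
argument of Lemma \ref{formal}(b) at split primes, therefore shows that
$(L_0,T_0,\kappa)$ is good.

Let $T$ consist of $T_0$ and the primes that ramify in $L/L_0$. In the situation
of Theorem \ref{main}, Lemma \ref{local}(a) applies to all primes in $T$. By
Lemma \ref{formal}, the triples $(L,T,\kappa)$ and $(L,T_0,\kappa)$ are good, and
they remain so if we replace $\Gamma$ by $\Gamma'=\kappa(G_L)$. For $i=1$ we get
$\mu=0$. For $i=0$, Nakayama's lemma shows that
$H^2(G_{L,T_0},\Z_p[[\Gamma']](\kappa))$ is torsion over $\Z_p[[\Gamma']]$,
which is the weak Leopoldt conjecture.

For Theorem \ref{generic}, take $i=1$ and let $\gamma$ be the product of $\kappa$
and the map $G_K\to\Z_p$ that defines the cyclotomic $\Z_p$-extension. It is
nontrivial on every decomposition group. Parts (a), (b), (c) and again (a) of
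Lemma \ref{formal} show that $(L,T,\widetilde\gamma)$ is good, where
$\widetilde\gamma\colon G_L\to\widetilde\Gamma=\Gal(\widetilde L/L)$. Hence
$\mu(\widetilde L/L)=0$.

Choose $g\ne0$ in $\F[[\widetilde\Gamma]]$ that kills $H(L,T,\widetilde\gamma)$
and that is divisible, for each $w\in T$, by $\gamma_w-1$ with
$\gamma_w\ne1$ in the decomposition group of $w$. By parts (a) and (d), every
surjection $\beta\colon\widetilde\Gamma\to\Z_p$ with $\beta(g)\ne0$ gives
$\mu=0$. This condition is open. To see that it is dense, let $\beta_0$ be any
surjection, and choose a basis $\gamma_1,\dots,\gamma_n$ with
$\beta_0(\gamma_1)=1$ and $\beta_0(\gamma_j)=0$ for $j>1$. Put $X_j=\gamma_j-1$.
The map $\beta$ with $\beta(\gamma_1)=1$ and $\beta(\gamma_j)=p^{m_j}$ sends $g$
to $g(X,X^{p^{m_2}},\dots,X^{p^{m_n}})$. Write $g=X_n^a(g_0+X_ng_1)$ with
$g_0\ne0$ not involving $X_n$. By induction we can choose $m_2,\dots,m_{n-1}$
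arbitrarily large with $\beta(g_0)\neq0$, and then $\beta(g)\ne0$ for all large
$m_n$.
\end{proof}

\begin{example}\label{iwasawaex}
Take $K=\Q(\sqrt{-3})$, $p=3$ and $L=K(\sqrt[3]{m})$, where $m$ is a product of
$s$ distinct primes congruent to $2$ modulo $3$. Then
$\mu(L\antiK/L)\ge s-1$ by \cite[Sec.~3]{HW}, so Theorem \ref{main} needs its
hypothesis on $L/K$. Theorem \ref{generic} applies, for every $p$, to all the
fields $\Q(\zeta_n,\sqrt[n]{m})$ with $n\ge3$.
\end{example}

\section{An Eisenstein point of weight zero}\label{eis}

From now on we fix $\theta$ and $S$ as in Theorem \ref{htwo}, and we let $S_0$ be
the set of primes in $S$ that do not divide $p$. Let $\psi_0$ be the
Teichm\"uller lift of the restriction of $\theta$ to the id\`eles of $F$. It is
totally even, and we write $\gf$ for the prime-to-$p$ part of its conductor. With
$\theta^c(g)=\theta(cgc)$, we put
$$
\xi=\overline\psi_0\,\omega^{-1}\colon G_F\to\F^\times
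\quad\textrm{and}\quad
\chi=\theta^c\omega^{-1}\colon G_K\to\F^\times ,
$$
where the bar denotes reduction. Then $\xi\chi^{-1}=\theta$ on $G_K$, and the
restriction of $\chi$ to $\Fh$ is $\overline\psi_0\,\omega^{-2}$. We also fix a
prime $\gs\notin S$ of $F$ that splits in $K$ and has residue characteristic
larger than $2d+1$. We let $\O$ be the ring of integers of a sufficiently large
finite extension of $\Q_p$, with residue field $\F$.

All Hilbert modular forms will have parallel weight, and {\it ordinary\/} means
ordinary at all primes $\gq\mid p$. For a prime $\gr\notin S\cup\{\gs\}$, to be
chosen below, let $\cH$ be the polynomial ring over $\O[\Fh]$ in the operators
$T_v$ for $v\notin S\cup\{\gr,\gs\}$ and $U_\gq$ for $\gq\mid p$. On forms of
weight $k$, the group $\Fh$ acts by the nebentypus times $\varepsilon^{k-2}$. For
a set $\cF$ of ordinary cuspidal eigenforms of weight 2, let $\T(\cF)$ be the
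closure of the image of $\cH$ in $\prod_\cF\overline\Z_p$. A {\it point\/} of
$\T(\cF)$ is an $\O$-algebra map $\cH\to\overline\Z_p$ that extends continuously
to $\T(\cF)$.

\begin{theorem}\label{point}
There exist a character $\zeta$ of finite order of the cyclotomic
$\Z_p$-extension of $F$, a prime $\gr$, and a set $\cF$ of ordinary cuspidal
eigenforms of weight $2$ and levels $\gf\gr p^n$, such that the following hold
with $\psi=\psi_0\zeta$ and $\rho=\psi\varepsilon^{-1}$.
\begin{enumerate}
\item[(a)] We have $\psi(\gr)=1$. The prime $\gr$ splits in $K$ if $d$ is odd, and
is inert if $d$ is even.
\item[(b)] Each form in $\cF$ is an unramified twist of the Steinberg
representation at $\gr$. Its nebentypus reduces to
$\overline\psi_0\,\omega^{-2}$ and equals $\psi_0$ on $O_v^\times$ for all
$v\nmid p$.
\item[(c)] The map $\cE\colon\cH\to\O$ given by
$$
T_v\mapsto1+\rho(v),\qquad U_\gq\mapsto1,\qquad
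t\mapsto(\rho\varepsilon^{-1})(t)\quad(t\in\Fh)
$$
is a point of $\T(\cF)$.
\end{enumerate}
\end{theorem}

Write $\T(\mathfrak n)$ for the algebra attached to all ordinary cuspidal
eigenforms of weight 2 and levels $\mathfrak np^n$. We use three facts from
\cite[Thms.~3.2--3.4]{Hi1}.
\begin{itemize}
\item The algebra $\T(\mathfrak n)$ is finite over $\O[[C]]$, where $C$ is the
narrow ray class group of conductor $\mathfrak np^\infty$.
\item The action of $\cH$ on ordinary cusp forms of any weight $k\ge2$ and level
$\mathfrak np^n$ factors through $\T(\mathfrak n)$.
\item A point of $\T(\mathfrak n)$ that restricts on $\Fh$ to $\varepsilon^{k-2}$
times a character of finite order, with $k\ge2$, comes from a cusp form of weight
$k$.
\end{itemize}
Fix a prime $v_1\notin S\cup\{\gs\}$. We will take $\gr\ne v_1$.

\begin{lemma}\label{notold}
For all $\zeta$ outside a finite set that does not depend on $\gr$, the map $\cE$
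is not a point of $\T(\gf)$.
\end{lemma}
\begin{proof}
The image $R$ of $\O[[C]][T_{v_1}]$ in $\T(\gf)$ does not depend on $\gr$. Let
$\Lambda$ be the Iwasawa algebra over $\O$ of the cyclotomic $\Z_p$-extension of
$F$. Replacing $\zeta$ by the universal character in the formulas for $\cE$
gives a map $\O[[C]][T_{v_1}]\to\Lambda$. Suppose that its specializations at
infinitely many $\zeta$ factor through $R$. A nonzero element of $\Lambda$ has
finitely many zeros, so the map itself factors through $R$. We specialize it at
$\varepsilon^k$ for a large multiple $k$ of $2(p-1)$. The resulting point of $R$
extends to the finite $R$-algebra $\T(\gf)$. It gives a cusp form of weight $k$
with $T_{v_1}$-eigenvalue $1+\psi_0(v_1)\Nm v_1^{k-1}$. This violates the trivial
bound $(\Nm v_1+1)\Nm v_1^{k/2-1}$.
\end{proof}

\begin{lemma}\label{cusp}
If $\psi$ ramifies at all primes above $p$ and $\psi(\gr)=1$, then $\cE$ is a
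point of $\T(\gf\gr)$.
\end{lemma}
\begin{proof}
For even $k\ge4$, let $E_k$ be the Eisenstein series $E_k(1,1)$ of level one, and
let $G_k$ be the Eisenstein series of level $\gr\cdot\operatorname{cond}(\psi)$
with coefficients
$$
c(\mathfrak m,G_k)=\sum_{\mathfrak d\mid\mathfrak m,\ \gr\nmid\mathfrak m/\mathfrak d}
\psi(\mathfrak d)\Nm\mathfrak d^{k-1}.
$$
By \cite[Thm.~2]{DK}, their normalized constant terms at a cusp $\mathcal A$ are
$b_k$ and $u_{\mathcal A}a_k$ respectively, where $u_{\mathcal A}$ does not depend
on $k$ and
$$
b_k=2^{-d}\zeta_F(1-k),\qquad a_k=2^{-d}L(\psi,1-k)(1-\Nm\gr^{-k}).
$$
Normalized constant terms are multiplicative. For even $j$ with
$4\le j\le k-4$, it follows that
$$
C_k=G_k-\frac{a_k}{a_jb_{k-j}}\,G_jE_{k-j}
$$
is a cusp form of weight $k$ and nebentypus $\psi$.

We now use the $p$-adic $L$-functions of \cite{DRi}. Fix a multiple $j$ of
$2(p-1)$ such that the $p$-adic zeta function of $F$ does not vanish at $1+j$. Let
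$k$ run through positive multiples of $2(p-1)$ that tend to $0$ in $\Z_p$. Then
$b_{k-j}$ has a nonzero limit, so the coefficients of $G_jE_{k-j}$ are bounded.
The values $L(\psi,1-k)$ are bounded because $\psi\ne1$, so $a_k\to0$.

Given $m$, the coefficients of $C_k$ and $G_k$ are therefore eventually congruent
modulo $p^m$. The form $G_k$ is a normalized eigenform with eigenvalues
$1+\psi(v)\Nm v^{k-1}$ for $T_v$ and $1$ for $U_\gq$. Hence we eventually have
$c(O_F,C_k|h)\equiv\cE(h)\bmod p^m$ for all $h\in\cH$. So $\cE$ modulo $p^m$
factors through the cuspidal Hecke algebra of weight $k$. As $\cE(U_\gq)=1$, it
factors through the ordinary part, and thus through $\T(\gf\gr)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Choose $\zeta$ outside the finite set of Lemma \ref{notold}, of order so large
that $\psi$ ramifies at all primes above $p$. Choose $\gr$ with Frobenius $1$ for
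$d$ odd, and $c$ for $d$ even, in the compositum of $K$ and the field defined by
$\psi$. This gives (a), and $\cE$ is a point of $\T(\gf\gr)$.

We divide the eigenforms that define $\T(\gf\gr)$ into finitely many classes,
according to the reduction of the nebentypus, its restriction to
$\prod_{v\nmid p}O_v^\times$, and whether the form is unramified at $\gr$. The
ring $\T(\gf\gr)$ embeds in the product of the algebras of these classes and
surjects onto each factor. The prime ideal defined by $\cE$ therefore comes from
one class $\cF$. The first two invariants of $\cF$ are those of
$\rho\varepsilon^{-1}$. By Lemma \ref{notold}, the forms in $\cF$ ramify at $\gr$.
Their local conductor is $\gr$ and their nebentypus is unramified there, which
gives (b).
\end{proof}

\section{Covers of Shimura curves}\label{covers}

We keep the data of Theorem \ref{point}. Let $B$ be a quaternion algebra over $F$
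that is split at exactly one real place, and whose set of ramified primes is empty
for $d$ odd and $\{\gr\}$ for $d$ even. We fix an embedding $K\subset B$. For
$v\in S_0$, let $D_v\subseteq K_v^\times$ be the inverse image of the maximal
compact subgroup of $K_v^\times/F_v^\times$, and put
$D=\Fh\prod_{v\in S_0}D_v$. For $r\ge1$ we choose a level
$\cU=\prod\cU_v\subset\widehat B^\times$, and splittings of the split algebras
$B_v$, as follows.
\begin{itemize}
\item For $v\notin S\cup\{\gr,\gs\}$, we take $\cU_v=\GL_2(O_v)$, with
$O_{K,v}\subset M_2(O_v)$.
\item The group $\cU_\gr$ contains $O_{K,\gr}^\times$. It is an Iwahori subgroup
for $d$ odd, and the maximal compact subgroup for $d$ even.
\item The algebra $K_\gs$ is diagonal, and $\cU_\gs$ is the kernel of
$\GL_2(O_\gs)\to\GL_2(O_F/\gs)$.
\item For $v\in S_0$, the group $\cU_v$ is normalized by $D_v$ and independent of
$r$. It is so small that $\chi$ is trivial on $K_v^\times\cap\cU_v$ and that
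Lemma \ref{occurs} holds.
\item For $\gq\mid p$, the group $\cU_\gq$ consists of the elements of
$\GL_2(O_\gq)$ congruent to $\mat**01$ modulo $p^r$.
\end{itemize}

Let $X_r/F$ be the Shimura curve with complex points
$B^\times\backslash((\C-\R)\times\widehat B^\times/\cU)$, completed by its cusps if
$F=\Q$. Let $\tau_0\in\C-\R$ be a fixed point of $K^\times$. We normalize the
canonical model so that the Artin symbol of $t\in\Kh$ sends the {\it CM point\/}
$[\tau_0,g]$ to $[\tau_0,tg]$. There are no elliptic points. Indeed, an elliptic
element would give a nontrivial root of unity of degree at most $2d$ that is
congruent to 1 modulo a prime above $\gs$.

Let $J_r$ be the Jacobian of $X_r$, so that $H_1(X_r(\C),\O)=T_pJ_r\otimes\O$. A
double coset $\coprod g_i\cU$ acts on divisors by
$[\tau,g]\mapsto\sum[\tau,gg_i]$, and $T_v$ and $U_\gq$ are the double cosets of
$\mat\varpi001$. By \cite{Ca1,Ca2}, the space $H_1(X_r(\C),\overline\Q_p)$ is a
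sum of copies of the two-dimensional Galois representations $V_\pi$, where $\pi$
runs over the cuspidal representations of weight 2 whose transfer to $B$ has
$\cU$-fixed vectors. For $v\notin S\cup\{\gr,\gs\}$ it is unramified, and
\begin{equation}\label{ES}
\Frob_v^2-T_v\Frob_v+\Nm v\cdot[\varpi_v]=0 .
\end{equation}
Here $[t]$ denotes the action of a central element $t$.

Let $N$ be the group of upper unipotent matrices in $\GL_2(O_F/\gs)$. Its order is
prime to $p$, and it acts on $X_r$ preserving each geometric component. We fix a
nontrivial character $\lambda\colon N\to\O^\times$ and put
$$
e=\frac1{\#N}\sum_{n\in N}\lambda(n)^{-1}n .
$$
This idempotent kills $H^0$, and it maps points of $X_r$ to elements of
$J_r\otimes\O$. We let $M_r$ be the direct summand of $eH_1(X_r(\C),\O)$ obtained by
taking the part on which all $U_\gq$ are invertible and localizing at the maximal
ideal of $\O[D]$ defined by $\chi$.

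For a prime $v$ of $F$ with inertia group $I_v$, let $M_r^v$ be the intersection of
$M_r$ with the span of all $(\iota-1)(M_r\otimes\Q)$ for $\iota\in I_v$. Thus
$M_r/M_r^v$ is torsion free and unramified at $v$. We call a map on $M_r$
{\it unramified at $v$\/} if it kills $M_r^v$.

\begin{theorem}\label{cover}
For some $r$ there exist a character $W\colon G_F\to\F^\times$ and a nonzero
$\O[G_F]$-linear map $f\colon M_r\to\F(W)$ with
$$
f\circ T_v=(1+\xi(v))f,\qquad f\circ U_\gq=f,\qquad f\circ t=\chi(t)f\quad(t\in D)
$$
that is of one of the following two types.
\begin{enumerate}
\item[(I)] We have $W=\xi$, and $f$ is unramified at $\gr$ if $d$ is even.
\item[(II)] We have $W=1$, and $f$ is unramified at all primes above $p$.
\end{enumerate}
\end{theorem}

The map $f$ defines the cover mentioned in the introduction. We will see in
Section \ref{koly} that type II does not occur; compare Vatsal's theorem
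\cite{Va2} on multiplicative subgroups of $J_0(N)$. The proof of Theorem
\ref{cover} needs two lemmas.

\begin{lemma}\label{occurs}
If the groups $\cU_v$ for $v\in S_0$ are small enough, then the eigenvalues of
every form in $\cF$ occur in some $M_r\otimes\overline\Q_p$.
\end{lemma}
\begin{proof}
By Theorem \ref{point}(b), the form transfers to a representation $\pi$ of
$\widehat B^\times$ with a vector fixed by $\cU_\gr$. Above $p$ we take the
ordinary vector. The $\cU_\gs$-fixed vectors of $\pi_\gs$ are the functions on
$\mathbf P^1(O_F/\gs)$, and $e$ does not kill them.

For $v\in S_0$, the conductor of $\pi_v$ equals that of its central character. So
$\pi_v$ is induced from a character $(\alpha_1,\alpha_2)$ of the Borel subgroup
$P$, with $\alpha_1$ and $\alpha_2\psi_0^{-1}$ unramified. On $F_v^\times$, the
central character is the Teichm\"uller lift of $\chi$ times an unramified character
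of $p$-power order. It therefore extends to a character $\chi'$ of $K_v^\times$ of
the same shape. Choose $g$ with $gK_v^\times g^{-1}\cap P=F_v^\times$. The set
$PgD_v$ is open, and compact modulo $P$. It supports a nonzero function in $\pi_v$
on which $D_v$ acts by $\chi'$. This function is fixed by an open subgroup that
depends only on the conductors of $\alpha_1$, $\alpha_2$ and $\chi'$, hence only on
$\theta$.
\end{proof}

\begin{lemma}\label{fingen}
The maps $M_{r+1}\to M_r$ are surjective, and $M_\infty=\varprojlim M_r$ is finitely
generated over the completed group ring of the central subgroup
$1+p(O_F\otimes\Z_p)$.
\end{lemma}
\begin{proof}
Let $\cU'\subset\cU$ be an open normal subgroup that differs from $\cU$ only above
$p$. The corresponding cover of curves is Galois and unramified. Since $e$ kills
$H^0$, the Hochschild--Serre sequence identifies $eH^1(X_r(\C),\F)$ with the
$\cU$-invariants of the same group at level $\cU'$. (For $F=\Q$ we remove the cusps
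here, which only enlarges $H^1$.) In particular pullback is injective, and dualizing
gives the first claim.

Consider an element of $\Hom(M_r,\F)$ that is fixed by $1+p(O_F\otimes\Z_p)$. It is
fixed by all integral matrices $\mat ab{c'}{d'}$ of unit determinant with
$c'\equiv0\bmod p^r$ and $d'\equiv1\bmod p$. For $r\ge2$, the double coset $U_p$ of
$\mat p001$ lowers $r$ by one in this condition. As $U_p$ is invertible on the
finite-dimensional space $\Hom(M_r,\F)$, our element comes from level $r=1$. So
these invariants have bounded dimension, and Nakayama's lemma gives the second
claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Let $\T$ be the inverse limit of the images of $\cH$ in $\operatorname{End}(M_r)$.
By the two lemmas, $M_\infty$ is a finitely generated faithful $\T$-module, and $\cE$
extends continuously to $\T$. Hence $V=M_\infty\otimes_{\T,\cE}\overline\Q_p$ is
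nonzero and finite-dimensional. By (\ref{ES}) and the Chebotarev theorem, we have
$(g-1)(g-\rho(g))=0$ on $V$ for all $g\in G_F$. The representations
$V\oplus V^\vee(\rho)$ and $(1\oplus\rho)^{\dim V}$ then have the same
characteristic polynomials, so every constituent of $V$ is $1$ or $\rho$.

The commutative group $D$ commutes with $G_F$, so $V$ has a one-dimensional quotient
for $G_F\times D$. After enlarging $\O$, we get a continuous surjection
$\widetilde f\colon M_\infty\to\O(\alpha)$ with $\alpha\in\{\rho,1\}$, on whose
target $\cH$ acts by $\cE$. Its reduction $f$ factors through $M_r$ for all large
$r$, and it has the required eigenvalues since $\rho$ reduces to $\xi$. If
$\widetilde f$ kills $\varprojlim M_r^v$, then by compactness $f$ kills $M_r^v$ for
all large $r$.

Suppose that $\alpha=\rho$ and that $d$ is even. Every $V_\pi$ that occurs is an
unramified twist of the special representation at $\gr$, by \cite{Ca2}. Therefore
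$\Frob_\gr^2$ acts on $M_r^\gr$ as $\Nm\gr^2[\varpi_\gr]$. This operator is mapped by
$\cE$ to $\psi(\gr)=1$, whereas $\rho(\Frob_\gr^2)=\Nm\gr^{-2}$. As $\O$ is torsion
free, $\widetilde f$ kills $\varprojlim M_r^\gr$, and $f$ has type I.

Suppose that $\alpha=1$, and let $\gq\mid p$. By \cite[Thm.~2]{Wi1}, the restriction
of an ordinary $V_\pi$ to $G_{F_\gq}$ has an unramified quotient of dimension one. So
if $\iota\in I_\gq$ corresponds to $t\in O_\gq^\times$, then $\iota$ acts on
$M_r^\gq$ by the determinant $\varepsilon(\iota)[t]$. This is mapped by $\cE$ to
$\rho(\iota)$, which differs from 1 for some $\iota$. Hence $\widetilde f$ kills
$\varprojlim M_r^\gq$, and $f$ has type II.
\end{proof}

We fix $r$ and $f$ as in the theorem, and drop $r$ from the notation. For a field
$E\supseteq F$, let $\delta\colon J(E)\otimes\O\to H^1(E,M)$ be the Kummer map
followed by the projection onto $M$.

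\begin{lemma}\label{kummer}
Let $E$ be a finite extension of $F_v$. For $P\in J(E)\otimes\O$, the image of
$\delta(P)$ in $H^1(E,M/M^v)$ is unramified.
\end{lemma}
\begin{proof}
The restriction to inertia is a homomorphism into the torsion free module $M/M^v$,
so we may tensor with $\Q$. For $v\nmid p$, the class $\delta(P)$ has finite order.
For $v\mid p$, it lies in $H^1_f$ by \cite[Ex.~3.11]{BK}. The group $H^1_f$ is
functorial, and for an unramified representation it consists of the unramified
classes.
\end{proof}

\section{Supersingular points}\label{super}

Let $F'$ be the finite abelian extension of $F$ generated by $K$, by $\mu_p$, by the
field defined by $\xi$, and by the totally real class field with group
$\Fh/F^\times(\Fh\cap\cU)$. Let $\cL$ be the set of primes
$\ell\notin S\cup\{\gr,\gs\}$ of $F$ that are unramified in $F'$ with Frobenius $c$.
A prime $\ell\in\cL$ is inert in $K$, and with $q=\Nm\ell$ we have
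\begin{equation}\label{ellprops}
p\mid q+1,\qquad f\circ T_\ell=0,\qquad W(\ell)=\pm1,\qquad
\varpi_\ell\in F^\times(\Fh\cap\cU).
\end{equation}
In particular, $\varpi_\ell$ acts trivially on $X$. We fix a place of $\overline F$
above $\ell$ and put $h_\ell=\mat{\varpi_\ell}001$. We recall the following facts from
\cite[Secs.~9--11]{Ca1}, \cite[Sec.~3]{CV} and \cite{Ja}, or from \cite{DRa} if
$F=\Q$.
\begin{enumerate}
\item[(S1)] The curve $X$ has a smooth proper model at $\ell$. On its geometric
special fibre $\overline X$ we have $T_\ell P=\Fr P+q\Fr^{-1}P$, where $\Fr$ is the
Frobenius map.
\item[(S2)] Let $B'$ be the totally definite quaternion algebra ramified at $\ell$ and
at the primes that ramify in $B$. It contains $K$, and we can identify $B'_v$ with
$B_v$ for $v\ne\ell$, compatibly with $K$, so that the following holds. The
supersingular points of $\overline X$ are identified with
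$B'^\times\backslash\widehat B'^\times/\cU'$, where $\cU'$ is maximal compact at
$\ell$ and equals $\cU$ elsewhere. This is compatible with Hecke correspondences away
from $\ell$, and $\Fr$ acts by an element $\Pi\in B_\ell'^\times$ of valuation
$\pm1$. If $g_\ell\in K_\ell^\times$, then $[\tau_0,g]$ reduces to the class of $g$.
\item[(S3)] The curve of level $\cU\cap h_\ell\,\cU h_\ell^{-1}$ has a proper model
whose geometric special fibre consists of two copies of $\overline X$. They cross
transversally, each supersingular point $P$ of the first being glued to $\Fr P$ on the
second. The two degeneracy maps $(\pi_1,\pi_2)$ restrict to $({\rm id},\Fr)$ on the
first copy and to $(\Fr,{\rm id})$ on the second.
\end{enumerate}

The supersingular points are fixed by $\Fr^2$, and $W(\ell)^2=1$. For a supersingular
point $P$ we can therefore define
$$
\varphi_\ell(P)=f\bigl(\delta(eP)(\Frob_\ell^2)\bigr)\in\F,
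$$
where $\delta$ is now the Kummer map over the field with $q^2$ elements. We view
$\varphi_\ell$ as a function on $B'^\times\backslash\widehat B'^\times$, and we let
$\widehat B'^\times$ act on such functions by right translation. Then $N$ acts on
$\varphi_\ell$ by $\lambda$, the group $D$ acts by $\chi$, the element $\Pi$ acts by
$\pm1$, and $U_\gq\varphi_\ell=\varphi_\ell$.

\begin{theorem}\label{nonzero}
There is a prime $\ell\in\cL$ with $\varphi_\ell\ne0$.
\end{theorem}

Let $u\in H^1(X(\C),\F)$ be the nonzero class obtained by composing $f$ with the
projection onto $M$. The next lemma is a form of Ihara's argument \cite{Ih}.

\begin{lemma}\label{ihara}
If $\varphi_\ell=0$, then $\pi_2^*u=\pm\pi_1^*u$.
\end{lemma}
\begin{proof}
Let $Y\to\overline X$ be the $\F$-torsor with class $u$, and put $a=W(\ell)=\pm1$.
Since $\Fr^*u=au$, the map $\Fr$ lifts to a map $\phi\colon Y\to Y$ with
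$\phi(y+x)=\phi(y)+ax$ for $x\in\F$. On the fibre over a supersingular point $P$, the
map $\phi^2$ is translation by some $\beta(P)\in\F$. On each component, $Y$ is pulled
back from the cover of the Jacobian defined by $u$. For $P$ and $P'$ on the same
component, we therefore have
$$
\pm\bigl(\beta(P)-\beta(P')\bigr)=f\bigl(\delta(P-P')(\Frob_\ell^2)\bigr)
=\varphi_\ell(P)-\varphi_\ell(P')=0,
$$
where we have used that $e$ is the identity on $M$.

On the first copy of $\overline X$ in (S3), the map $\phi$ gives an isomorphism
$\pi_1^*Y\to\pi_2^*Y$ that multiplies the action of $\F$ by $a$. On the second copy,
$\phi$ gives an isomorphism in the other direction, and we take its inverse. At the
crossing point above $P$, these two isomorphisms differ by $\pm\beta(P)$. They
therefore glue after we translate the first by a locally constant function. This gives
$\pi_2^*u=a\pi_1^*u$ on the special fibre, and proper base change gives it on the
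generic fibre.
\end{proof}

Let $B^1$ be the algebraic group of elements of reduced norm 1 in $B$. We use the
following case of \cite[Thm.~B]{PR}: {\it if a set of primes contains all but finitely
many primes of a Chebotarev class, and no prime that ramifies in $B$, then $B^1$ has
trivial congruence kernel with respect to this set and the infinite places.} The
Margulis--Platonov conjecture, which is a hypothesis in \cite{PR}, is known for $B^1$,
see \cite[Ch.~9]{PlR}.

\begin{proof}[Proof of Theorem \ref{nonzero}]
Suppose that $\varphi_\ell=0$ for all $\ell\in\cL$. Let $\mathcal G$ be the restricted
product of the groups $\SL_2(F_\ell)$ for $\ell\in\cL$. It acts smoothly on the direct
limit of $H^1(\,\cdot\,,\F)$ over all levels that agree with $\cU$ outside $\cL$. By
Lemma \ref{ihara}, the image of $u$ in this limit is fixed by $\SL_2(O_\ell)$ and by
its conjugate under $h_\ell$. These two groups generate $\SL_2(F_\ell)$, so the image
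of $u$ is fixed by $\mathcal G$.

Choose a component of $X(\C)$ on which $u\ne0$. It is uniformized by the group
$\Theta$ of elements of $B^\times\cap g\,\cU g^{-1}$ of totally positive norm, for some
$g\in\widehat B^\times$. We view $u$ as a nonzero homomorphism $\Theta\to\F$. Put
$\Theta^1=\Theta\cap B^1(F)$, and let $\Theta_\cL$ be the group of elements of $B^1(F)$
that lie in $g\,\cU g^{-1}$ at all primes outside $\cL$. Let $\widehat\Theta$ be the
completion of $\Theta_\cL$ for the topology defined by the subgroups of finite index in
$\Theta^1$. By strong approximation, $\widehat\Theta$ is an extension of $\mathcal G$
by a profinite group $\mathcal C$. We have an exact sequence of continuous cohomology
groups
\begin{equation}\label{infres}
\Hom(\widehat\Theta,\F)\to\Hom(\mathcal C,\F)^{\mathcal G}\to H^2(\mathcal G,\F).
\end{equation}
The group $\Hom(\mathcal C,\F)$ is the direct limit of $\Hom(\,\cdot\,,\F)$ over the
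congruence subgroups of $\Theta^1$ of level supported in $\cL$. By the first paragraph,
$u|_{\mathcal C}$ lies in the middle term of (\ref{infres}).

Take $n\in N$ with $\lambda(n)\ne1$. By strong approximation there is a
$\gamma\in B^1(F)$ such that $g^{-1}\gamma g$ reduces to $n$ at $\gs$ and lies in
$\cU_v$ for all $v\ne\gs$. Conjugation by $\gamma$ preserves all the groups above, and
it multiplies $u$ by $\lambda(n)^{\pm1}$. It acts on (\ref{infres}) with order prime to
$p$, because $\gamma^{\#N}\in\Theta^1$.

The action on the last term is trivial, since $\gamma$ induces an inner automorphism of
$\mathcal G$. By \cite{PR}, every homomorphism $\Theta_\cL\to\F$ extends continuously to
$$
\prod_{v\notin\cL}\bigl(B^1(F_v)\cap g_v\,\cU_vg_v^{-1}\bigr).
$$
It is trivial on the factor at $\gs$, whose order is prime to $p$, and $\gamma$ acts on
the other factors by inner automorphisms. So $\gamma$ acts trivially on the first term
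as well, and hence on the middle term. We conclude that $u|_{\mathcal C}=0$.

Now $u|_{\Theta^1}$ factors through the closure of $\Theta^1$ in $\mathcal G$. This
closure contains $\gamma$, so $u|_{\Theta^1}=0$. Finally, $\gamma$ acts trivially on
$\Theta/\Theta^1$, which embeds in $F^\times$ by the norm. Hence $u=0$ on $\Theta$, a
contradiction.
\end{proof}

\section{Kummer classes of CM points}\label{classes}

For each $\gq\mid p$ we choose $\gamma=\gamma_\gq\in O_{K,\gq}$. If $\gq\in\Sigma$, we
take an element of $K_\gq^\times$ with no positive power in $F_\gq$. Otherwise $\gq$
splits, and we take a nontrivial idempotent. Choose $b_\gq\in\GL_2(F_\gq)$ such that
\begin{equation}\label{embed}
b_\gq^{-1}(a+w\gamma)b_\gq=
\begin{pmatrix}a+w\Tr\gamma&w\\-w\Nm\gamma&a\end{pmatrix}
\qquad(a,w\in F_\gq).
\end{equation}
Fix $n_0$ with $\varpi_\gq^{n_0}\in p^rO_\gq$ for all $\gq$. We let $n=(n_\gq)$ run over
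the tuples with $n_\gq\ge n_0$ for $\gq\in\Sigma$ and $n_\gq=n_0$ otherwise, and we put
$$
g_n=\prod_{\gq\mid p}b_\gq\begin{pmatrix}\varpi_\gq^{n_\gq}&0\\0&1\end{pmatrix},\qquad
V_n=\Kh\cap g_n\,\cU g_n^{-1},\qquad G_n=\Kh/K^\times V_n .
$$
The group $G_n$ is the Galois group over $K$ of the field of definition of
$[\tau_0,g_n]$. By (\ref{embed}), the component of $V_n$ at $\gq$ consists of the
$a+w\gamma$ with $a\in1+p^rO_\gq$ and $w\in\gq^{n_\gq}$. The absence of elliptic points
gives $K^\times\cap V_n\subset F^\times$.

The image of $\Fh$ in $G=\varprojlim G_n$ is finite. It follows that $G$ has a finite
torsion subgroup $\Delta$, and that $G/\Delta=\Gamma$. The image $\overline D$ of $D$ is
contained in $\Delta$. The character $\chi$ factors through every $G_n$, since the
components of $V_n$ above $p$ are pro-$p$ groups. We put
$$
\eta=W\chi^{-1}=\begin{cases}\theta&\textrm{for type I,}\\
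\omega(\theta^c)^{-1}&\textrm{for type II.}\end{cases}
$$
For $\ell\in\cL$, the group $G_{K_\ell}$ has trivial image in $G$ by (\ref{ellprops}). It
therefore acts trivially on $A_\eta$ and $A_\eta^*$, and cohomology classes restrict to
homomorphisms on it.

\begin{theorem}\label{system}
There are classes $z$ and $y_\ell$, for $\ell\in\cL$, in $H^1(K,A_\eta)$ with the
following properties.
\begin{enumerate}
\item[(a)] The class $z$ is unramified outside $S\cup\{\gr,\gs\}$, and $y_\ell$ is
unramified outside $S\cup\{\gr,\gs,\ell\}$.
\item[(b)] If $f$ has type I and $d$ is even, then $y_\ell$ is unramified at $\gr$. If
$f$ has type II, then $y_\ell$ is locally trivial at all primes above $\Sigma$.
\item[(c)] We have $y_\ell(\iota)=\pm z(\Frob_\ell^2)$ for a generator $\iota$ of tame
inertia at $\ell$.
\item[(d)] If $\Delta$ injects into $G_n$, then the image of $z(\Frob_\ell^2)$ in
$\F[G_n/\Delta]$ is
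$$
\sum_{s\in G_n/\overline D}\chi(s)^{-1}\varphi_\ell(sg_n)\cdot s .
$$
\end{enumerate}
\end{theorem}

We first construct classes with coefficients in $M$. We let $G_K$ act on $\O[G_n]$ by
multiplication. The element
$$
\mathcal P_n=\sum_{s\in G_n}e[\tau_0,sg_n]\otimes s\in J(\overline F)\otimes\O[G_n]
$$
is then $G_K$-invariant, and it has a Kummer class $\delta(\mathcal P_n)$ in
$H^1(K,M[G_n])$. Let $n'$ be obtained by increasing one $n_\gq$ by 1. The kernel of
$G_{n'}\to G_n$ is $V_n/V_{n'}$, and it is represented by the $1+w\gamma$ with
$w\in\gq^{n_\gq}/\gq^{n_\gq+1}$. By (\ref{embed}), the elements
$g_n^{-1}(1+w\gamma)g_{n'}$ represent the cosets in $U_\gq$. Hence $\mathcal P_{n'}$ maps
to $U_\gq\mathcal P_n$, and we can define
$$
Z=\varprojlim_n\ \prod_\gq U_\gq^{-n_\gq}\,\delta(\mathcal P_n)\in H^1(K,M[[G]]).
$$

For $\ell\in\cL$, we repeat the construction with $g_nh_\ell$ in place of $g_n$. We
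obtain a group $G'$ and a class $Z'\in H^1(K,M[[G']])$. The kernel of $G'\to G$ is the
cyclic group $O_{K,\ell}^\times/(O_\ell+\ell O_{K,\ell})^\times$ of order $q+1$. It is
generated by the image $\sigma$ of a generator $\iota$ of tame inertia. This kernel
permutes the cosets in $T_\ell$ simply transitively, so $Z'$ maps to $T_\ell Z$.

\begin{lemma}\label{congruence}
Choose a cocycle that represents $Z$, and put $m=Z(\Frob_\ell^2)$. Then $Z'$ is
represented by a cocycle that vanishes on the inertia group at $\ell$ and whose image in
$M[[G]]$ is $g\mapsto T_\ell Z(g)+(g-1)b$, with $b=q\Fr^{-1}m$.
\end{lemma}
\begin{proof}
The point $[\tau_0,sg_nh_\ell]$ occurs in the divisor $T_\ell[\tau_0,sg_n]$. If $P$ is the
reduction of $[\tau_0,sg_n]$, then this divisor reduces to $(q+1)\Fr P$ by (S1) and (S2).
So $[\tau_0,sg_nh_\ell]$ reduces to $\Fr P$. Local Kummer classes at $\ell$ can be computed
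after reduction, because the kernel of reduction is uniquely $p$-divisible. On
$G_{K_\ell}$, the class $Z'$ is therefore the image of $\Fr Z$ under the map
$M[[G]]\to M[[G']]$ given by $\sum_{i=0}^q\sigma^i$. We change the cocycle $Z'$ by a
coboundary so that this holds for cocycles. Then $Z'$ vanishes on inertia, as $Z$ does.

The image of $Z'$ in $M[[G]]$ has the form $g\mapsto T_\ell Z(g)+(g-1)b$ for some $b$.
Evaluating at $\Frob_\ell^2$ gives
$$
(\Fr^2-1)b=\bigl((q+1)\Fr-T_\ell\bigr)m=q\Fr^{-1}(\Fr^2-1)m .
$$
By the Weil bounds, $\Fr^2-1$ is injective on $M[[G]]$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{system}]
Write $G'=\Gamma\times\Delta'$ with $\Delta'$ finite. All Galois modules in this proof are
obtained by tensoring a finite $\F[\Delta']$-module with $\Omega(W\kappa)$. Such a module
has no nonzero invariants under $G_K$, nor under an inertia group above $\Sigma$. On these
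modules, $H^1(K,\,\cdot\,)$ is therefore left exact, and so is $H^1(K_w,\,\cdot\,)$ for $w$
above $\Sigma$.

Put $R=\F[[G]](W)$ and $R'=\F[[G']](W)/(\sigma-1)^2$. Since $p\mid q+1$, we have an exact
sequence
$$
0\longrightarrow R\xrightarrow{\ \sigma-1\ }R'\longrightarrow R\longrightarrow0 .
$$
As $f\circ T_\ell=0$, the class $f(Z')\in H^1(K,R')$ comes from a unique class
$Y\in H^1(K,R)$. Let $\widetilde b\in R'$ be a lift of $f(b)$. By Lemma \ref{congruence},
the class $Y$ is represented by the cocycle with
$(\sigma-1)Y(g)=f(Z'(g))-(g-1)\widetilde b$. This gives
\begin{equation}\label{finsing}
Y(\iota)=-f(b)=\pm f(m).
\end{equation}

For $t\in D$, the Hecke action of $t$ multiplies $\mathcal P_n$ by the image of $t^{-1}$ in
$G_n$, and likewise for the points $[\tau_0,sg_nh_\ell]$. Since $f\circ t=\chi(t)f$, the
classes $f(Z)$ and $Y$ are killed by the ideal $\mathfrak a\subset\F[[G]]$ generated by the
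$\chi(t)t-1$ for $t\in\overline D$. Multiplication by $\sum_{t\in\overline D}\chi(t)t$
identifies $R/\mathfrak aR$ with the submodule of $R$ killed by $\mathfrak a$. By left
exactness, $f(Z)$ and $Y$ come from unique classes in $H^1(K,R/\mathfrak aR)$. We define $z$
and $y_\ell$ to be the images of these classes under
$$
R/\mathfrak aR\to A_\eta,\qquad s\mapsto\chi(s)^{-1}\kappa(s).
$$
Part (c) follows from (\ref{finsing}). The image of $f(m)$ in $\F[G_n]$ is
$$
\sum_{s\in G_n}\varphi_\ell(sg_n)s
=\Bigl(\sum_{t\in\overline D}\chi(t)t\Bigr)\sum_{s\in G_n/\overline D}\varphi_\ell(sg_n)s,
$$
and this gives (d).

Let $v\notin S\cup\{\gs,\ell\}$ be a prime at which $f$ is unramified. This is automatic for
$v\ne\gr$. Inertia at $v$ acts trivially on $R'$, and all our CM points are defined over
extensions of $K$ that are unramified above $v$. By Lemma \ref{kummer}, the cocycle $f(Z')$
vanishes on the inertia groups of $K$ above $v$, and hence so does $y_\ell$. The same argument
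applies to $z$. This proves (a) and the first half of (b).

Finally, let $f$ have type II, and let $w$ lie above $\Sigma$. Lemma \ref{kummer} and
Shapiro's lemma show, at each finite level, that $f(Z')$ restricts to zero on the inertia
group at $w$. The same then holds with coefficients in $\F[[G']]$. This module has no inertia
invariants, so $f(Z')$ is trivial on $G_{K_w}$. By left exactness, so is $y_\ell$.
\end{proof}

\section{Nonvanishing}\label{nonvan}

In this section we use equidistribution to pass from Theorem \ref{nonzero} to a statement about
the tower $K_\Sigma$.

\begin{theorem}\label{nontorsion}
The class $z$ is not torsion.
\end{theorem}

We fix $\ell\in\cL$ with $\varphi=\varphi_\ell\ne0$, and a prime $\gp\in\Sigma$. Call an id\`ele
$t\in\Kh$ {\it rational\/} if $t_\gp\in K^\times F_\gp^\times$. We use the following result of
Cornut and Vatsal \cite[Cor.~2.10]{CV}, which rests on Ratner's theorems.

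\begin{theorem}\label{CVthm}
Let $\cU''\subset\widehat B'^\times$ be a compact open subgroup, and let
$t_1,\dots,t_k\in\Kh$ be pairwise distinct modulo rational id\`eles. The following holds for all
$g\in B_\gp'^\times$ outside a set that is compact modulo $K_\gp^\times$. Suppose that
$s_0\in\Kh$ and $x_1,\dots,x_k\in\widehat B'^\times$ satisfy $\nrd x_i=\nrd(t_is_0g)$ modulo
$F_+^\times\nrd\cU''$. Then there is an $s\in\Kh$ with $t_isg=x_i$ in
$B'^\times\backslash\widehat B'^\times/\cU''$ for all $i$.
\end{theorem}

Here $F_+^\times$ is the group of totally positive elements. The theorem says nothing about the
subgroup $\Delta_1\subseteq\Delta$ of elements represented by rational id\`eles, so we treat that
subgroup by hand. Put $V=\bigcap V_n=\prod V_v$, and let $Q_v$ be the torsion subgroup of
$K_v^\times/F_v^\times V_v$. Since $K^\times\Fh$ is closed in $\Kh$, the quotient of $G$ by the
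finite image of $\Fh$ is $\Kh/K^\times\Fh V$. We have $V_\gp\subset F_\gp^\times$ and
$K^\times\cap F_\gp^\times=F^\times$, so $\bigoplus_{v\ne\gp}K_v^\times/F_v^\times V_v$ injects
into this quotient. For $v\in S_0$, the group $Q_v$ is the image of $D_v$. We conclude that
\begin{equation}\label{rational}
\Delta_1/\overline D\cong\prod_{v\ne\gp,\ v\notin S_0}Q_v .
\end{equation}
The factor $Q_v$ is trivial unless $v$ divides $p$, or ramifies in $K$, or equals $\gs$. For the
finitely many $v\notin S_0\cup\{\gp\}$ of these three kinds, we choose representatives for $Q_v$
and put
$$
\vartheta_v=\sum_{t\in Q_v}\chi(t)^{-1}\,t\,g_{n,v},\qquad
\Phi=\Bigl(\prod_v\vartheta_v\Bigr)\varphi .
$$
Here $g_{n,v}$ is the component of $g_n$ at $v$. The function $\Phi$ does not depend on $n_\gp$.

\begin{lemma}\label{test}
If $n_\gq$ is large enough for all $\gq\in\Sigma-\{\gp\}$, then $\Phi$ is not fixed by $N$.
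\end{lemma}
\begin{proof}
We apply the operators $\vartheta_v$ one at a time, with $\vartheta_\gs$ last. Operators at
different primes commute. So when we come to $v$, the function $\varphi'$ obtained so far has the
same invariance properties at $v$ as $\varphi$, and $N$ acts on it by $\lambda$. We show that
$\varphi'\ne0$ implies $\vartheta_v\varphi'\ne0$.

Suppose that $v\nmid p$ ramifies in $K$. Then $Q_v$ is represented by 1 and a uniformizer $t$ of
$K_v$. If $\vartheta_v\varphi'=0$, then $\varphi'$ is fixed by $\SL_2(O_v)$ and by its conjugate
under $t$, hence by $\SL_2(F_v)$. By strong approximation, $\varphi'$ factors through the reduced
norm. This is impossible, since $N$ acts on it by $\lambda$.

Suppose that $v=\gq$ divides $p$. The function $\varphi'$ is fixed by
$\mat{O_\gq^\times}{O_\gq}01$ and by $U_\gq$. There is therefore a linear map $j$ on the space of
locally constant, compactly supported functions $F_\gq\to\F$ that sends the characteristic
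function of the ball $w+aO_\gq$ to $\mat aw01\varphi'$. We claim that $j$ is injective. Its kernel
is stable under translations. Suppose that it contains a nonzero function with support in
$\gq^{-m}$. As $\gq^{-m}$ is a pro-$p$ group and $\F$ has characteristic $p$, the span of the
translates of this function under $\gq^{-m}$ contains a nonzero invariant. So the characteristic
function of $\gq^{-m}$ lies in the kernel. But its image is a translate of $\varphi'$, which proves
the claim.

By the choice of $\gamma$, the finite group $Q_\gq$ is represented by elements $t=1+w\gamma$ with
distinct $w$. The choice of representatives does not affect $\vartheta_\gq\varphi'$. Formula
(\ref{embed}) gives
$$
b_\gq^{-1}\,t\,g_{n,\gq}=
\begin{pmatrix}\varpi_\gq^{n_\gq}\Nm t&w\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-\varpi_\gq^{n_\gq}w\Nm\gamma&1\end{pmatrix}.
$$
If $\gq\in\Sigma$ and $n_\gq$ is large, then the second matrix fixes $\varphi'$, and the balls
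$w+\gq^{n_\gq}\Nm t$ are disjoint. The same holds for $\gq\notin\Sigma$, since then $\Nm\gamma=0$,
each $\Nm t$ is a unit, and the $w$ are distinct modulo $\gq^{n_\gq}$. So
$b_\gq^{-1}\vartheta_\gq\varphi'$ is the image under $j$ of a nonzero function.

Finally, $Q_\gs$ is represented by the matrices $\mat a001$ with $a\in(O_F/\gs)^\times$. They send
$\varphi'$ to eigenvectors for pairwise distinct nontrivial characters of $N$. Hence
$\vartheta_\gs\varphi'$ is not fixed by $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nontorsion}]
It suffices to prove that $z(\Frob_\ell^2)\ne0$. We fix large $n_\gq$ for
$\gq\in\Sigma-\{\gp\}$, and then take $n_\gp$ large. Put $g=g_{n,\gp}$, and let
$t_1=1,t_2,\dots,t_k\in\Kh$ represent $\Delta/\Delta_1$. By Theorem \ref{system}(d) and
(\ref{rational}), the coefficient of the class of $s\in\Kh$ in the image of $z(\Frob_\ell^2)$ is
$\chi(s)^{-1}$ times
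\begin{equation}\label{coefficient}
\sum_{i=1}^k\chi(t_i)^{-1}\Phi(t_isg).
\end{equation}

By Lemma \ref{test}, there are $x,x'\in\widehat B'^\times$ with $\nrd x=\nrd x'$ and
$\Phi(x)\ne\Phi(x')$. The pair $x\Pi,x'\Pi$ has the same property, because $\Pi\Phi=\pm\Phi$. The
subgroup $F_+^\times\Nm(\Kh)$ has index 2 in $\Fh$, and it does not contain $\nrd\Pi$ since $\ell$
is inert. After replacing the first pair by the second if necessary, we can therefore choose $s_0$
with $\nrd(s_0g)\in F_+^\times\nrd x$.

As $n_\gp$ grows, $g$ leaves every compact set modulo $K_\gp^\times$. We apply Theorem \ref{CVthm}
with a group $\cU''$ that fixes $\Phi$ and with $x_i=t_is_0g$ for $i\ge2$, once for $x_1=x$ and once
for $x_1=x'$. The two resulting values of (\ref{coefficient}) differ by $\Phi(x)-\Phi(x')$, so one
of them is nonzero.
\end{proof}

\section{Kolyvagin's argument}\label{koly}

It remains to pair the classes $y_\ell$ with the cohomology of $A_\eta^*$. Since the coefficients
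form a domain, a single auxiliary prime is enough.

\begin{lemma}\label{cheb}
Let $x\in H^1(G_{K,S},A_\eta^*)$ be a class that is not torsion. Then there is a prime $\ell\in\cL$
with $x(\Frob_\ell^2)\ne0$ and $z(\Frob_\ell^2)\ne0$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the absolute Galois group of the maximal abelian extension of $K$. For every
$g\in G_K$, the element $\eta\kappa(g)-1$ kills $H^1(G_K/\mathcal N,A_\eta)$. By Theorem
\ref{nontorsion}, the class $z$ therefore restricts to a nonzero homomorphism on $\mathcal N$. It
satisfies $z(ghg^{-1})=\eta\kappa(g)z(h)$. The homomorphism $h\mapsto z(chc)$ satisfies the same
relation with the character $\eta^c\kappa^{-1}$. These characters differ, as $\kappa$ has infinite
order. It follows that
$$
h\mapsto z((ch)^2)=z(chc)+z(h)
$$
is a nonzero homomorphism on $\mathcal N$. The same argument applies to $x$.

A group is not the union of two proper subgroups, so there is an $h\in\mathcal N$ at which both
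homomorphisms are nonzero. Thus the set of $g\in G_F$ that restrict to $c$ on $F'$ and satisfy
$x(g^2)\ne0$ and $z(g^2)\ne0$ is not empty. This set is open, so it contains Frobenius elements
for infinitely many primes.
\end{proof}

\begin{lemma}\label{reciprocity}
Let $x\in H^1(G_{K,S},A_\eta^*)$. Suppose that, for every $\ell\in\cL$, the local pairing of
$y_\ell$ and $x$ vanishes at all primes above $p$, and also at $\gr$ if $d$ is even. Then $x$ is
torsion.
\end{lemma}
\begin{proof}
Suppose not, and choose $\ell$ as in Lemma \ref{cheb}. The local pairings of $y_\ell$ and $x$ take
values in $\Omega$, and their sum is zero. Outside $S\cup\{\gr,\gs,\ell\}$ they vanish because both
classes are unramified. Let $v$ be a prime of $S_0$, or $\gs$, or $\gr$ with $d$ odd. Then either
$v$ splits in $K$, or $\eta$ ramifies at the unique prime above $v$. By Lemma \ref{local}, the class
$y_\ell$ is locally torsion above $v$, and the pairing vanishes there too.

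Only the term at $\ell$ is left. As $x$ is unramified at $\ell$, this term is a unit times
$y_\ell(\iota)\,x(\Frob_\ell^2)$. By Theorem \ref{system}(c) it is nonzero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{htwo}]
We first show that $f$ does not have type II. The map $f$ does not depend on $\Sigma$, so for this
step we may let $\Sigma$ consist of all primes above $p$. Since $K$ has $d$ complex places, the
Euler characteristic formula shows that $H^1(G_{K,S},A_\eta^*)$ has rank at least $d$. If $d$ is
even, then $d\ge2$, and the unramified cohomology of $A_\eta^*$ at the inert prime $\gr$ has rank at
most one. In all cases there is therefore a class $x$ that is not torsion, and that is locally
trivial at $\gr$ if $d$ is even. For type II, the classes $y_\ell$ are locally trivial above $p$ by
Theorem \ref{system}(b). This contradicts Lemma \ref{reciprocity}.

Hence $f$ has type I, and $\eta=\theta$. We return to the given set $\Sigma$. Let
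$x\in H^1(G_{K,S},A_\theta^*)$ be locally trivial at all primes above $S$. If $d$ is even, then both
$x$ and $y_\ell$ are unramified at $\gr$. By Lemma \ref{reciprocity}, the class $x$ is torsion.
Poitou--Tate duality now shows that the kernel of
$$
H^2(G_{K,S},A_\theta)\longrightarrow\bigoplus_{w\mid S}H^2(K_w,A_\theta)
$$
is torsion. The target is torsion by Lemma \ref{local}, and the theorem follows.
\end{proof}

\end{document}
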